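\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bQ}{\mathbf Q}
\DeclareMathOperator{\sech}{sech}

\title{Soliton resolution for the elastic rod equation near Camassa-Holm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution in the energy space for Dai's elastic rod equation when its parameter $\gamma$ is close to, and different from, the Camassa-Holm value $\gamma=1$. These equations are Hamiltonian and nonintegrable. Every conservative solution with $H^1$ data splits, as $t\to+\infty$, into decoupled solitary waves, which are smooth if $\gamma<1$ and cusped if $\gamma>1$. The remainder tends to zero in $H^1(|x|\ge\beta t)$ for every $\beta>0$, and it becomes uniformly small on the whole line. No condition of size, sign or decay is imposed, and the solution may break. The main step is a one-sided Liouville theorem: for a solution localized on the right, the speed of its exponential tail has a strict net increase unless the solution is a solitary wave.
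\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
We study the elastic rod equation of Dai \cite{Dai},
\begin{equation}\label{Rod}
\partial_tu+\partial_x\Big(\frac\gamma2u^2+(1-\partial_x^2)^{-1}\Big(\frac{3-\gamma}2u^2+\frac\gamma2u_x^2\Big)\Big)=0,\qquad (t,x)\in\R^2,
\end{equation}
where $u$ is real-valued and $\gamma$ is a material constant. It is invariant under translations and under $u\mapsto cu(ct,x)$, $c\neq0$. It conserves the energy and the Hamiltonian
\[
E[u]=\int(u^2+u_x^2),\qquad F[u]=\int(u^3+\gamma uu_x^2).
\]
For $\gamma=1$, \eqref{Rod} is the Camassa-Holm equation (CH) \cite{CH}, the only integrable member of the family \cite{Iv}.

Smooth solutions can develop an infinite slope in finite time. Following the work of Bressan and Constantin on CH \cite{BC}, Holden and Raynaud \cite{HR} constructed a global \emph{conservative solution} $(u,\mu)$ of \eqref{Rod} for every $u_0\in H^1(\R)$. Here $\mu_t$ is the energy measure. Its absolutely continuous part is $(u^2+u_x^2)dx$, and its total mass is constant.

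\subsection{Solitons, peakons and cuspons}
For $\gamma>0$, \eqref{Rod} has the solitary waves $c\varphi(x-ct)$, $c\ne0$, where $\varphi>0$ is even, decays exponentially and solves
\[
(1-\gamma\varphi)(\varphi')^2=\varphi^2(1-\varphi).
\]
The profile is smooth if $\gamma<1$, it is the peakon $e^{-|x|}$ if $\gamma=1$, and it has a cusp if $\gamma>1$ \cite{DH,Le}. Constantin and Strauss proved the orbital stability of the peakon \cite{CS} and of the smooth waves \cite{CS2}. Palacios \cite{Pa} recently proved that of the cuspons of CH with linear dispersion. Molinet \cite{Mo} obtained a Liouville theorem and the asymptotic stability of the peakon when $u-u_{xx}$ is a nonnegative measure. See \cite{CLLW} for smooth CH solitons.

Far from solitary waves, what is known for CH comes from integrability. Eckhardt and Teschl \cite{ET} showed by inverse spectral theory that sufficiently decaying solutions split into peakons; see also \cite{Ec}. Alejo, Cortez, Kwak and Mu\~noz \cite{ACKM} pointed out that nothing comparable was available for nonintegrable modifications of CH. By virial methods they proved decay in $|x|\le t^{1/2}/\log t$ for solutions bounded in $H^1\cap L^1$, with an argument that extends to \eqref{Rod}. The region $t^{1/2}\lesssim|x|\ll t$ was left open. Related decay results for the $b$-family are in \cite{Ho}.

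\subsection{Main results}
We describe the solution on the whole line, for all data of finite energy.

\begin{thm}[Soliton resolution]\label{T1}
There is $\gamma_0>0$ with the following property. Let $0<|\gamma-1|\le\gamma_0$, let $u_0\in H^1(\R)$, and let $u$ be the conservative solution of \eqref{Rod} with data $u_0$. There is an at most countable, possibly empty, family of speeds $c_j\ne0$ and $C^1$ curves $x_j(t)$, with
\[
\sum_jc_j^2E[\varphi]\le E[u_0],\qquad x_j'(t)\to c_j,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j)
\]
as $t\to+\infty$, such that for every $\beta\in(0,1)$ the remainder
\[
r_\beta(t,x):=u(t,x)-\sum_{|c_j|\ge\beta}c_j\varphi(x-x_j(t))
\]
satisfies
\begin{equation}\label{Res}
\lim_{t\to+\infty}\|r_\beta(t)\|_{H^1(|x|\ge\beta t)}=0,\qquad
\limsup_{t\to+\infty}\|r_\beta(t)\|_{L^\infty(\R)}\le C\beta^{1/24}.
\end{equation}
The constant $C$ depends only on $E[u_0]$ and $\gamma$.
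\end{thm}

\begin{rem}
The number $\gamma_0$ does not depend on the data. The convergence holds in continuous time, and the theorem also holds for $t\to-\infty$.
\end{rem}

\begin{rem}
It follows that $u\to0$ uniformly in any region $|x|=o(t)$, with no $L^1$ hypothesis. It also follows that there are no breathers of any speed: a nonzero solution that is time-periodic up to a translation is a solitary wave.
\end{rem}

\begin{rem}
We do not compute $\gamma_0$, and we do not treat $\gamma$ far from $1$. We do not claim that the $c_j$ are distinct, nor that they account for all the energy. Part of the energy may remain in $|x|=o(t)$ as radiation of vanishing amplitude.
\end{rem}

The proof rests on the following rigidity result. It holds in the class of Definition \ref{Sol}, which contains the conservative solutions and their weak limits.

\begin{thm}[One-sided Liouville theorem]\label{T2}
Let $0<|\gamma-1|\le\gamma_0$. Let $(u,\mu)$ be a nonzero solution on $\R^2$ such that, for some $\theta>0$,
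\begin{equation}\label{Loc}
\sup_{t\le0}\ e^{-\theta t}\int e^x\,d\mu_t<\infty .
\end{equation}
Then there are speeds $\theta\le c_-\le c_+$ and a $C^1$ function $s(t)$ such that, as $t\to\pm\infty$, we have $s'(t)\to c_\pm$ and, for every $D$,
\[
u(t,\cdot+s(t))\to c_\pm\varphi\ \text{ in }H^1(-D,\infty),\qquad
\mu_t\big((s(t)-D,\infty)\big)\to\|c_\pm\varphi\|^2_{H^1(-D,\infty)}.
\]
If $c_-=c_+$, then $(u,\mu)$ is a solitary wave.
\end{thm}

Nothing is assumed about the left part of the solution, or about the sign of $u-u_{xx}$.

The idea is as follows. Under \eqref{Loc} the solution has a tail $\cA(t)e^{-x}$ at $+\infty$, as in \cite{HMPZ,Br}. We regard $\cA$ as data and rebuild the solution from right to left. Since the source of the nonlocal term is positive, this gives an inequality for the speed $h=\cA/\int_{-\infty}^t\cA$ of the tail. The inequality says that $\log h$ can decrease only by a small fraction of its own recent variation. This forces $\log h$ to have bounded variation. The limit $\gamma\to1$ is singular, because characteristics need a time of order $|\log|\gamma-1||$ to cross the crest. The estimates must therefore be uniform through that layer.

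To pass from rigidity to asymptotics we use limit solutions and monotonicity of the localized energy, following Martel and Merle \cite{MM}; see also \cite{MMT,DM,Mo}. One more ingredient is needed, because the leading wave could slowly lose speed to whatever follows it. We exclude this with an exactly monotone functional, based on the positivity of the flux of $F$.

\subsection*{Organization of this paper}
Section \ref{S2} fixes the class of solutions. Sections \ref{S3} and \ref{S4} prove Theorem \ref{T2}. Section \ref{S5} contains the virial estimates for the Hamiltonian, and Section \ref{S6} proves Theorem \ref{T1}.

\section{Preliminaries}\label{S2}

\subsection{Lagrangian solutions}
From now on we replace $u$ by $\gamma u$ and set $\ve=(1-\gamma)/\gamma$. Then \eqref{Rod} becomes
\[
u_t+uu_x+P_x=0,\qquad P=(1-\partial_x^2)^{-1}\big(\tfrac12u_x^2+(1+\tfrac32\ve)u^2\big).
\]
We assume $0<|\ve|\le\ve_0$, where $\ve_0$ is a small absolute constant.

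\begin{defn}\label{Sol}
A \emph{solution} is a triple $(q,U,H)$ of locally Lipschitz functions of $(t,\xi)\in\R^2$, with $H$ bounded, that has the following properties. For each $t$, the functions $q$ and $H$ are nondecreasing in $\xi$, $q$ is onto $\R$, $q_\xi+H_\xi$ is locally bounded away from zero, and
\begin{equation}\label{Cone}
U^2q_\xi^2+U_\xi^2\le q_\xi H_\xi\quad\text{a.e.}
\end{equation}
Moreover
\[
q_t=U,\qquad U_t=\tfrac12(L-R),\qquad H_t=(1+\ve)U^3-(R+L)U,
\]
where, with $p=\frac12H_\xi+\frac12(1+3\ve)U^2q_\xi$,
\[
R(\xi)=\int_\xi^\infty e^{q(\xi)-q(\xi')}p\,d\xi',\qquad L(\xi)=\int_{-\infty}^\xi e^{q(\xi')-q(\xi)}p\,d\xi'.
\]
We define $u$ by $u(t,q)=U$, and $\mu_t$ as the image of $H_\xi\,d\xi$ under $q(t,\cdot)$.
\end{defn}

By \cite{HR}, every $u_0\in H^1$ generates such a triple with equality in \eqref{Cone} and $\mu_0=(u_0^2+u_{0,x}^2)dx$; this is the conservative solution. For any solution, $\mu_t\ge(u^2+u_x^2)dx$ and the mass $E_0=\mu_t(\R)$ is constant. Hence $u$ is bounded and uniformly $\frac12$-H\"older continuous in $(t,x)$. We also regard $R$, $L$ and $P=\frac12(R+L)$ as functions of $x$.

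Set
\[
J=q_\xi,\qquad N=U_\xi+Uq_\xi,\qquad S=H_\xi+2UU_\xi,\qquad Y=R-\tfrac{1+\ve}2U^2.
\]
Then \eqref{Cone} reads $N^2\le JS$, and $0\le S\le2H_\xi$. Differentiation in $\xi$ gives, for a.e.\ $\xi$,
\begin{gather}
J_t=N-UJ,\qquad N_t=\tfrac12S+(\ve U^2-Y)J,\qquad S_t=US+2(\ve U^2-Y)N,\label{JNS}\\
Y_\xi=YJ-\tfrac12S-\ve UN.\label{Yxi}
\end{gather}
Since $\int_{-\infty}^xe^{x'-x}(u^2+\frac12u_x^2)dx'\ge\frac12u(x)^2$, we have
\begin{equation}\label{Lpos}
L-\tfrac12U^2\ge-|\ve|U^2.
\end{equation}

We say that pairs $(u_n,\mu_n)$ of bounded mass converge \emph{locally} if $u_n$ converges locally uniformly and $\mu_n$ converges vaguely. They converge \emph{cleanly} if, in addition, no mass escapes to $+\infty$. Both notions are metrizable.

\begin{lem}\label{Comp}
Given a solution and points $(t_n,x_n)$, a subsequence of $(u,\mu)(t_n+t,x_n+\cdot)$ converges locally to a solution, locally uniformly in $t$.
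\end{lem}

\begin{proof}
Translate, and relabel so that $q+H=\xi$ at the new time $t=0$. By \eqref{JNS}, the triples are uniformly Lipschitz on bounded time intervals, and $q_\xi+H_\xi\gtrsim e^{-C|t|}$. Apply the Arzel\`a--Ascoli theorem. The derivatives in $\xi$ converge weakly-$*$, so $R$ and $L$ converge. The convex constraint \eqref{Cone} is preserved.
\end{proof}

\subsection{Local conservation laws}
A direct computation from Definition \ref{Sol} gives
\[
(UH_\xi+\ve U^3q_\xi)_t=-\big(RL+PU^2-(\tfrac34+\ve)U^4\big)_\xi.
\]
Together with the equation for $H$, this yields $\partial_t\mu+\partial_xj=0$ and $\partial_tn+\partial_xk=0$, where
\begin{equation}\label{Flux}
\begin{gathered}
j=u\mu+\big(2Pu-(1+\ve)u^3\big)dx,\qquad n=u\mu+\ve u^3dx,\\
k=u^2\mu+\big(RL+Pu^2-\tfrac34u^4\big)dx\ \ge\ \tfrac14u^2\mu+RL\,dx.
\end{gathered}
\end{equation}
Define
\[
W(t,a)=\int\sech(x-a)\,d\mu_t(x).
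\]
Then $u^2\lesssim W\sim P$ and $|\partial_aW|\le W$.

Let $\phi>0$ satisfy $\phi(x)\le e^{3|x-x'|/2}\phi(x')$. Young's inequality for convolutions gives
\begin{equation}\label{Young}
\int\phi W^2dx\lesssim\sum_{i\in\mathbb Z}\phi(i)\mu([i,i+1))^2\lesssim\int\phi W\,d\mu.
\end{equation}
Therefore, for every $\theta>0$,
\begin{equation}\label{jest}
\int\phi\,d|j|\le\int\phi\,\big(\tfrac\theta2+C_\theta W\big)d\mu.
\end{equation}
Let $\Phi(x)=\frac34\int_{-\infty}^xe^{-3|x'|/2}dx'$, and let $\Gamma(t)$ be a line of speed $\theta$. By \eqref{jest}, there is $\eta(\theta)>0$ such that
\begin{equation}\label{Kato}
\frac d{dt}\int\Phi(x-\Gamma)d\mu_t\lesssim e^{-3D/2}\qquad\text{whenever }W\le\eta(\theta)\text{ on }[\Gamma-D,\Gamma+D].
\end{equation}
If $\theta$ is large in terms of $E_0$, the left side is always nonpositive.

\subsection{The solitary wave}
Let $\sigma=\ve e^\tau/4$ and
\begin{equation}\label{Bar}
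\begin{gathered}
\bar v=\frac1{1+e^{-\tau}(1+\sigma)^2},\qquad \bar\psi=\bar v^{1/2}e^{-\tau/2}(1+\sigma),\qquad\bar\alpha=2\sigma\bar v^{3/2}e^{-\tau/2},\\
\bar b=2\bar v\bar\psi-\bar\alpha=2\bar v^{3/2}e^{-\tau/2},\qquad \bar y=\tfrac12\ve\sigma\bar v^2,\qquad\log\bar w=-\tau+\int_{-\infty}^\tau\bar v .
\end{gathered}
\end{equation}
Note that $\bar\psi^2=1-\bar v$. With $\tau=t-\xi$, one checks that
\[
q=t+\log\bar w,\qquad U=\bar v,\qquad (J,N,S)=(\bar\psi^2,\bar\psi\bar\alpha,\bar\alpha^2)
\]
is a solution, for which $Y=\bar y$ and $L=\bar\psi\bar b+\frac12\bar v^2$. It is the wave $Q(x-t)$, where $Q$ is a translate of $\gamma\varphi$. For $c>0$ we write
\[
\bQ_c=\big(cQ,\ c^2(Q^2+Q'^2)dx\big).
\]
For this state $j=c\mu$, $\mu(\R)=c^2E_1$ and $n(\R)=c^3F_1$, with $E_1,F_1>0$.

\section{Solutions localized on the right}\label{S3}

In this section and the next, the solution is nonzero and satisfies \eqref{Loc}. By \eqref{jest} with $\phi=\min(e^x,M)$ and Gronwall's lemma, $\int e^xd\mu_t$ is locally bounded for $t\in\R$. Except in the next lemma, implicit constants are absolute.

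\subsection{Coordinates attached to the tail}

\begin{lem}
The characteristics that have a finite limit as $t\to-\infty$ can be labelled by this limit $\xi\in\R$. Along them $(J,N,S)=(\psi^2,\psi a,a^2)$, where
\begin{equation}\label{Spin}
\psi_t=\tfrac12(a-U\psi),\qquad a_t=\tfrac12Ua+(\ve U^2-Y)\psi,\qquad(\psi,a)\to(1,0)\text{ as }t\to-\infty.
\end{equation}
\end{lem}

\begin{proof}
For $t\le0$ we have $R+L+u^2\lesssim e^{\theta t-x}$. Hence a characteristic through $(t,x)$, with $t\le0$ and $x-\theta t$ large, stays within $Ce^{(\theta t-x)/2}$ of $x$ at all earlier times and converges. The labels in question form a half-line, which the limit maps continuously onto $\R$.

Along these characteristics $U$ and $Y$ decay exponentially, so \eqref{JNS} is an exponentially small perturbation of a nilpotent system. Its solutions grow at most polynomially, and $S$ converges exponentially fast. The limit of $S$ is zero, since $\mu_t\to0$ on compact sets. By $N^2\le JS$, $N$ also decays exponentially, and $J$ has a limit $J_-$.

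A solution of \eqref{JNS} with this behaviour is determined by $J_-$, so it equals $J_-(\psi^2,\psi a,a^2)$. Evaluating at $t=0$ shows that $J_-$ is locally bounded above and away from zero. Since $J_-$ is the derivative of the limit map, the relabelling is locally bi-Lipschitz.
\end{proof}

Taking the square root of the Jacobian is a device known from the Hunter--Saxton equation \cite{Le2}. Now define, integrating over all characteristics,
\[
\cA(t)=\frac12\int_{-\infty}^t\!\int e^qp\,d\xi\,dt',\qquad\cB(t)=\int_{-\infty}^t\cA,\qquad h=\frac\cA\cB,\qquad s=\log\cB.
\]
Then $\cA'>0$, $s'=h$, and $s$ ranges over $\R$. We use $s$ as the time variable and set
\begin{equation}\label{gdef}
g=\frac d{ds}\log h=\frac{\cA'\cB}{\cA^2}-1>-1 .
\end{equation}
We have $e^q(R+L+U^2)\lesssim\cA'$. The quantity $(e^qU)_t=e^q(U^2+\frac12L-\frac12R)$ tends to $\cA'$ as $\xi\to\infty$. Therefore
\begin{equation}\label{Tail}
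|e^qU|\lesssim\cA,\qquad|e^q-e^\xi|\lesssim\cB,\qquad\lim_{\xi\to\infty}e^qU=\cA.
\end{equation}

Let $\tau=s-\xi$, and let $\mathsf D=\partial_s+\partial_\tau$ be the derivative along characteristics. Put
\[
v=U/h,\qquad\alpha=a/h,\qquad y=Y/h^2,\qquad w=e^{q-s},\qquad b=2v\psi-\alpha.
\]
From \eqref{Spin}, \eqref{Yxi}, \eqref{Tail} and $(e^qU)_\xi=e^q\psi a$ we obtain
\begin{gather}
\mathsf D\psi=\tfrac12(\alpha-v\psi),\qquad\mathsf D\alpha=(\tfrac12v-g)\alpha+(\ve v^2-y)\psi,\label{E1}\\
wv=1-I,\qquad I:=\int_{-\infty}^\tau w\psi\alpha,\qquad y=w\int_{-\infty}^\tau w^{-1}\big(\tfrac12\alpha^2+\ve v\psi\alpha\big),\label{E2}\\
w=1+e^{-\tau}-\int_{-\infty}^\tau e^{\tau'-\tau}I(s-\tau+\tau',\tau')\,d\tau'.\label{E3}
\end{gather}
The integrals in \eqref{E2} are taken at fixed $s$; Lemma \ref{Crude} shows that they converge absolutely. Equation \eqref{E3} is the integrated form of $\mathsf Dw=w(v-1)$. This is a Volterra system in $\tau$ whose only input is $g$. The solitary wave \eqref{Bar} solves it with $g=0$.

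There is one further relation. Using $(e^qU^2)_\xi=e^q(2U\psi a-U^2\psi^2)$, write $e^qp$ in two ways:
\[
\begin{aligned}
e^qp&=e^q\big(\tfrac12a^2+2U\psi a+\tfrac32\ve U^2\psi^2\big)-\tfrac32(e^qU^2)_\xi\\
&=e^q\big(\tfrac12(2U\psi-a)^2+\tfrac32\ve U^2\psi^2\big)+\tfrac12(e^qU^2)_\xi .
\end{aligned}
\]
Insert these in $2\cA'=\int e^qp$. For a.e.\ $s$ and all $\tau_0\le\tau_1$,
\begin{equation}\label{Key}
\begin{aligned}
2(1+g)={}&2wv^2\big|_{\tau_0}+\int_{-\infty}^{\tau_0}w\big(\tfrac12\alpha^2+2v\psi\alpha+\tfrac32\ve v^2\psi^2\big)\\
&+\int_{\tau_0}^{\tau_1}w\big(\tfrac12b^2+\tfrac32\ve v^2\psi^2\big)+w\big(h^{-2}L-\tfrac12v^2\big)\big|_{\tau_1}.
\end{aligned}
\end{equation}
By \eqref{Lpos}, the last term is at least $-|\ve|wv^2|_{\tau_1}$. This is all that we use about the left part of the solution.

\subsection{A first lower bound}

\begin{lem}\label{Crude}
For $\tau\le0$,
\begin{equation}\label{Apriori}
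w\sim e^{-\tau},\qquad|v|\lesssim e^\tau,\qquad|\psi|\lesssim1,\qquad|\alpha|\lesssim|\ve|e^{2\tau},\qquad|y|\lesssim\ve^2e^{3\tau}.
\end{equation}
Moreover $h\le4\|u\|_{L^\infty}$, and $g\ge-C|\ve|^\kappa$ a.e., for an absolute constant $\kappa\in(0,\frac14]$.
\end{lem}

\begin{proof}
First let $\tau\le\tau_*$, where $-\tau_*$ is a large absolute constant. By \eqref{Tail}, $e^q\sim e^\xi$, $|U|\lesssim\cA e^{-\xi}$ and $|Y|\lesssim\cA'e^{-\xi}$. Since $\cA$ increases, $\int_{-\infty}^t\cA^2\le\cA\cB$. Thus \eqref{Spin} gives $|a|\lesssim\cA e^{-\xi}$ and $\psi=1+O(e^\tau)$. Then \eqref{Yxi} gives $|Y|\lesssim\cA^2e^{-2\xi}$, and \eqref{Spin} improves to $|a|\lesssim\cA\cB e^{-2\xi}$. In other words,
\[
K:=\sup_{s\in\R,\ \tau\le\tau_*}e^{-2\tau}|\alpha|\lesssim1.
\]
Now $|y|\lesssim(K^2+|\ve|K)e^{3\tau}$, and $-g\le1$ gives
\begin{equation}\label{Dalpha}
\mathsf D|\alpha|\le(1+\tfrac12|v|)|\alpha|+|\ve v^2-y||\psi|.
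\end{equation}
Hence $K\lesssim|\ve|+Ke^{\tau_*}$, so $K\lesssim|\ve|$. This proves \eqref{Apriori} for $\tau\le\tau_*$.

For $\tau\ge\tau_*$, work in the domain of dependence of a given point. Let $\mathcal N(\tau)$ be the supremum of $|\alpha|+|y|+|I|+|w-1-e^{-\tau}|$ over the part of this domain with $\tau_*\le\tau'\le\tau$. While $\mathcal N\le\frac12$ and $\int_{\tau_*}^\tau\mathcal N\le1$, we have $w\sim1$, $0<v\lesssim1$ and $|\psi|\lesssim1$. Then \eqref{E2}, \eqref{E3} and \eqref{Dalpha} give
\[
\mathcal N\lesssim|\ve|+\int_{\tau_*}^\tau(|\ve|+\mathcal N).
\]
So $\mathcal N\lesssim|\ve|e^{C_0\tau}$ for an absolute $C_0\ge1$. This bound holds up to $\tau_c=\kappa\log(1/|\ve|)$, where $\kappa=1/(2+2C_0)$, and there $\mathcal N\lesssim|\ve|^{1/2}$. This completes the proof of \eqref{Apriori}. It also shows that $v(s,0)\ge\frac14$, which bounds $h$.

Finally use \eqref{Key} with $\tau_0=\tau_1=\tau_c$. The first term is $2(1-I)^2/w=2+O(|\ve|^\kappa)$. The sum of the others is at least $-C|\ve|^{1/2}\tau_c$.
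\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

Set
\[
\nu=\frac\kappa4,\qquad\Lambda=\log\frac4{|\ve|},\qquad\omega(s)=\int_{-\infty}^se^{\nu(s'-s)}|g(s')|\,ds'.
\]
The crest of the solitary wave is at $\tau=\Lambda$, and its left tail begins at $\tau=2\Lambda$. We write $[f]=f-\bar f$ for the difference with \eqref{Bar} at the same value of $\tau$. On $[0,2\Lambda]$ we use the weights
\[
\psi_*=e^{-\tau/2}+|\ve|e^{\tau/2},\qquad\alpha_*=|\ve|e^{\tau/2},\qquad m=|\ve|(1+\tau)+\ve^2e^\tau .
\]

\subsection{Uniform comparison with the solitary wave}

\begin{lem}\label{Lip}
There is an absolute $c_0>0$ with the following property. Given $(s,\tau)$, let $\omega_*=\omega(s)e^{\nu\tau_+}$ and $d=(\tau-2\Lambda)_+$. Suppose that $\omega_*e^{3d/2}\le c_0$. Then, at $(s,\tau)$:
\begin{enumerate}
\item If $\tau\le0$, then $e^{-3\tau/2}|[\alpha]|+|[\psi]|+|[w]|+e^{-\tau}|[v]|\lesssim|\ve|\omega_*$.
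\item If $0\le\tau\le2\Lambda$, then $|[\alpha]|\lesssim\omega_*\alpha_*$, $|[\psi]|\lesssim\omega_*\psi_*$ and $|[w]|+|[v]|\lesssim\omega_*m$.
\item If $\tau\ge2\Lambda$, then $|[\alpha]|+|[\psi]|+|[v]|+|[\log w]|\lesssim\omega_*e^{3d/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the given point $(s_0,\tau_1)$. We may assume $\tau_1\ge0$. All suprema are taken in the domain
\[
\{s\le s_0,\ s-\tau\ge s_0-\tau_1\},
\]
which is closed under the integrations in \eqref{E1}--\eqref{E3}. On any characteristic of this domain, the integral of $|g|$ from the parameter value $\tau\le0$ onwards is at most $\omega_*e^{-\nu\tau}$. We shall use
\begin{equation}\label{Diff}
\begin{aligned}
\mathsf D[\alpha]-\tfrac12\bar v[\alpha]&=(\tfrac12[v]-g)\alpha+[(\ve v^2-y)\psi],\\
\mathsf D[\psi]+\tfrac12\bar v[\psi]&=\tfrac12[\alpha]-\tfrac12[v]\psi .
\end{aligned}
\end{equation}

\emph{Step 1: the right tail $\tau\le0$.} Both solutions satisfy \eqref{Apriori}. Hence
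\[
A=\sup|\ve|^{-1}e^{-3\tau/2}|[\alpha]|,\qquad B=\sup|[\psi]|
\]
are finite. By \eqref{E2} and \eqref{E3},
\[
\sup|[w]|\le\sup|[I]|\lesssim|\ve|\big(A+B+\sup|[w]|\big).
\]
It follows that
\[
|[I]|+|[w]|+e^{-\tau}|[v]|\lesssim|\ve|(A+B),\qquad|[y]|\lesssim\ve^2e^{5\tau/2}(A+B).
\]
Along a characteristic, $\int_{-\infty}^\tau|g\alpha|\lesssim|\ve|\omega_*e^{(2-\nu)\tau}$. Thus \eqref{Diff} gives $B\lesssim|\ve|(A+B)$ and $A\lesssim\omega_*+B+|\ve|A$. This proves (1).

\emph{Step 2: the crest region $0\le\tau\le2\Lambda$.} Here $\bar v\sim\bar w\sim1$, $|\bar\psi|\lesssim\psi_*$, $|\bar\alpha|\lesssim\alpha_*$ and $|\bar y|\lesssim\ve^2e^\tau$. Also
\[
\int_0^{2\Lambda}(1-\bar v)+\int_0^{2\Lambda}(m+e^{-\tau})\lesssim1 .
\]
Let
\[
A(\tau)=\omega_*+\sup_{[0,\tau]}\frac{|[\alpha]|}{\alpha_*},\qquad B(\tau)=\omega_*+\sup_{[0,\tau]}\frac{|[\psi]|}{\psi_*},\qquad M=A+B.
\]
We argue as long as $M\le1$ and $|[w]|\le\bar w/2$. Since $\psi_*\alpha_*=|\ve|+\ve^2e^\tau$,
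\[
|[I]|\lesssim|\ve|\omega_*+\int_0^\tau(|\ve|+\ve^2e^{\tau'})\big(M+\sup|[w]|\big)d\tau'.
\]
By \eqref{E3} and Gronwall's lemma, and then by \eqref{E2},
\[
|[I]|+|[w]|+|[v]|\lesssim mM,\qquad|[y]|\lesssim\ve^2e^\tau M.
\]
Therefore
\[
\big|[(\ve v^2-y)\psi]\big|\lesssim(|\ve|+\ve^2e^\tau)\psi_*M\lesssim(m+e^{-\tau})\alpha_*M.
\]
The propagators of the two equations in \eqref{Diff} are comparable to $e^{(\tau-\tau')/2}$ and $e^{-(\tau-\tau')/2}$. Since $e^{\tau/2}\psi_*$ increases, we obtain
\[
A\lesssim\omega_*+\int_0^\tau(m+e^{-\tau'})M\,d\tau',\qquad B\lesssim A+\int_0^\tau mM\,d\tau'.
\]
Gronwall's lemma gives $M\lesssim\omega_*$. For $c_0$ small this closes the bootstrap and proves (2).

\emph{Step 3: the left tail $\tau\ge2\Lambda$.} Let $\iota$ be the sign of $\ve$. The functions $\bar v$, $\bar\alpha$, $\bar y$ and $\bar\psi-\iota$ are $O(e^{-d})$. We use \eqref{E1} and the differentiated form of \eqref{E2},
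\[
\partial_\tau v=\psi^2v-\psi\alpha,\qquad\partial_\tau y=-\psi^2y+\tfrac12\alpha^2+\ve v\psi\alpha.
\]
Let $\Sigma=|[y]|+|[\alpha]|+|[v]|+|[\psi]|$. By Step 2, $\Sigma\lesssim\omega_*$ at $d=0$. As long as $\Sigma\le\delta\le1$,
\[
\partial_\tau[y]=-[y],\qquad\mathsf D[\alpha]=-\iota[y]-g\alpha,\qquad\partial_\tau[v]=[v]-\iota[\alpha],\qquad\mathsf D[\psi]=\tfrac12([\alpha]-\iota[v]),
\]
up to errors $O((e^{-d}+\delta)\Sigma)$. The term $g\alpha$ has integral $O(\omega_*)$.

This system is triangular, and its largest growth rate is $1$. We solve the equations in the order written, in the norm $\sup e^{-3d/2}|\cdot|$. On $d\ge d_0$ the errors are absorbed, provided that $d_0$ is large and $\delta$ is small, both absolute. On $[0,d_0]$ we apply Gronwall's lemma. Thus $\Sigma\lesssim\omega_*e^{3d/2}$, which closes the bootstrap for $c_0$ small. Finally, $\mathsf D[\log w]=[v]$.
\end{proof}

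\subsection{The inequality for the speed}

\begin{prop}\label{Speed}
For a.e.\ $s$ we have $g(s)\ge-C|\ve|^{\kappa/2}\omega(s)$.
\end{prop}

\begin{proof}
Let $\Omega$ be any number larger than $\omega(s)e^{2\nu\Lambda}$. Since $e^{2\nu\Lambda}\sim|\ve|^{-\kappa/2}$, it suffices to prove $g(s)\ge-C|\ve|^\kappa\Omega$. If $\Omega$ exceeds a small absolute constant, this is Lemma \ref{Crude}.

Otherwise, define $d_1$ by $e^{-3d_1}=\Omega$. Then $\Omega e^{5d_1/3}=\Omega^{4/9}$ is small. So Lemma \ref{Lip} applies for all $\tau\le\tau_1:=2\Lambda+d_1$, with $\omega_*e^{3d/2}\le\Omega e^{5d/3}$. Write \eqref{Key} with this $\tau_1$ and with $\tau_0=\Lambda$, and subtract the same identity for the solitary wave. We estimate the four terms.

The first term contributes $O(\Omega m(\Lambda))=O(|\ve|\Lambda\Omega)$.

In the first integral, the part $\tau\le0$ contributes $O(|\ve|\Omega)$. On $[0,\Lambda]$ we have $\alpha_*^2+\psi_*\alpha_*+|\ve|\psi_*^2\lesssim|\ve|$, so this part contributes $O(|\ve|\Lambda\Omega)$.

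In the second integral we use
\[
[wb^2]\ge[w]\bar b^2+2w\bar b[b].
\]
On $[\Lambda,2\Lambda]$ we have $\psi_*\sim\alpha_*$, $|[b]|\lesssim\Omega\alpha_*$ and $\bar b\lesssim e^{-\tau/2}$. So the difference of the integrands is at least $-C|\ve|\Omega$. On $[2\Lambda,\tau_1]$ we have $w\sim\bar w\sim\bar v\sim e^{-d}$ and $\bar b\lesssim|\ve|e^{-2d}$. There the difference is at least
\[
-C|\ve|\big(\Omega e^{-d/3}+\Omega^2e^{7d/3}\big).
\]
The integral of this over $0\le d\le d_1$ is at least $-C|\ve|\Omega$.

For our solution, the last term is at least
\[
-|\ve|wv^2\big|_{\tau_1}\ge-C|\ve|\big(e^{-3d_1}+\Omega^2e^{7d_1/3}\big)\ge-C|\ve|\Omega.
\]
For the solitary wave it equals $\bar w\bar\psi\bar b=O(|\ve|\Omega)$.

Altogether, $g(s)\ge-C|\ve|\Lambda\Omega$.
\end{proof}

\subsection{End of proof of Theorem \ref{T2}}
Fix $s_0\in\R$ and $0<\lambda\le\nu/2$. Write $\langle f\rangle=\int_{-\infty}^{s_0}e^{\lambda(s-s_0)}f\,ds$.

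By \eqref{Loc}, $\cB\le Ce^{\theta t}$ for $t\le0$. Since $dt=ds/h$,
\[
\int_s^{s_0}h^{-1}\le C(s_0)+\frac{s_0-s}\theta,\qquad\text{hence}\qquad\lambda\langle h^{-1}\rangle\le\frac1\theta+\lambda C(s_0).
\]
In particular $h\ge\theta/2$ along a sequence $s\to-\infty$. We integrate by parts along this sequence, recalling that $h$ is bounded and $g>-1$. Jensen's inequality then gives
\[
\langle g\rangle=\log h(s_0)+\lambda\langle\log h^{-1}\rangle\le\log h(s_0)+\log\big(\theta^{-1}+\lambda C(s_0)\big),
\]
and $\langle|g|\rangle<\infty$.

By Fubini's theorem, $\langle\omega\rangle\le2\nu^{-1}\langle|g|\rangle$. For $\ve_0$ small, Proposition \ref{Speed} therefore gives $\langle g_-\rangle\le\frac14\langle|g|\rangle$. Since $|g|=g+2g_-$, this means
\begin{equation}\label{TV}
\langle|g|\rangle\le2\langle g\rangle .
\end{equation}
Letting $\lambda\to0$, we find
\[
\int_{-\infty}^{s_0}|g|\le2\log\frac{h(s_0)}\theta.
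\]
As $h$ is bounded, $g\in L^1(\R)$. Hence $h$ has limits $c_\pm$ at $\pm\infty$, and $c_-\ge\theta$. Letting $\lambda\to0$ and $s_0\to\infty$ in \eqref{TV},
\[
\int_\R|g|\le2\log\frac{c_+}{c_-}.
\]

Since $g\in L^1$, $\omega(s)\to0$ as $s\to\pm\infty$. By Lemma \ref{Lip}, $(w,v,\psi,\alpha)(s,\cdot)$ converges locally uniformly to \eqref{Bar}. Now
\[
q-s=\log w,\qquad U=hv,\qquad H_\xi=h^2(\alpha^2-2v\psi\alpha+2v^2\psi^2),
\]
and $H_\xi\lesssim h^2e^{2\tau}$ for $\tau\le0$. Also $\log\bar w$ maps $\R$ onto $\R$. Hence $(u,\mu)(t,\cdot+s(t))$ converges cleanly to $\bQ_{c_\pm}$. Since $\mu\ge(u^2+u_x^2)dx$, this implies convergence in $H^1(-D,\infty)$. Shifting $s$ by a constant gives the statement of the theorem.

If $c_-=c_+$, then $g=0$ and $\omega=0$. By Lemma \ref{Lip}, the solution is the solitary wave. \qed

\section{Virial estimates for the Hamiltonian}\label{S5}

From now on constants may depend on $E_0$ and $\ve$. We fix a smooth function $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\chi(0)=\frac12$ and $\chi'>0$ on $(-1,1)$.

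\subsection{The zero-speed region}

\begin{lem}\label{Slow}
For $0<\beta<1$, $\ \limsup_{t\to+\infty}\|u(t)\|_{L^\infty(|x|\le\beta t)}\lesssim\beta^{1/24}$.
\end{lem}

\begin{proof}
The function $\mathcal F(t,a)=\int\chi(x-a)dn_t$ is bounded. By \eqref{Flux} and the Sobolev inequality for $u^2$,
\[
\partial_t\mathcal F(t,a)\gtrsim\sup_{|x-a|\le1/2}u(t,x)^4.
\]
Hence $\mathcal F(t,0)$ converges, and $\int_0^\infty\|u\|^4_{L^\infty(|x|\le B)}dt\lesssim B+1$.

Take $B=\beta T+1$ with $T$ large. There are $t_1\in[T/2,T]$ and $t_2\in[T+1,2T]$ at which $|u|\lesssim\beta^{1/4}$ on $[-B,B]$. At these times $|\mathcal F(t_i,a)-\mathcal F(t_i,0)|\lesssim\beta^{1/4}$ for $|a|\le\beta T$. Therefore
\[
\int_T^{T+1}u(t,a)^4dt\lesssim\mathcal F(t_2,a)-\mathcal F(t_1,a)\lesssim\beta^{1/4}+o(1).
\]
By H\"older continuity, the left side controls $|u(T,a)|^6$.
\end{proof}

\subsection{Monotonicity behind a solitary wave}
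For parameters $A,\lambda>0$ set
\[
G(t,a)=\int\chi(x-a)(dn_t-\lambda\,d\mu_t),\qquad\Psi=G-A\lambda W^2.
\]

\begin{lem}\label{Gap}
Let $c>0$. There are positive constants $A,\lambda,\eta_0,D,\delta$, with $\lambda$ as small as we wish, such that the following holds. On a compact time interval, let $\zeta(t)$ be continuous. Suppose that $(u,\mu)(t,\cdot+\zeta(t))$ is within $\delta$ of $\bQ_c$ in the local metric. Let $a_0\le\min\zeta-3D$, and define
\[
\mathcal M(t)=\max\big\{\Psi(t,a):\ a_0\le a\le\zeta(t)-D,\ \ W(t,\cdot)\le\eta_0\text{ on }[a,\zeta(t)-D]\big\}.
\]
Then $\mathcal M$ is nondecreasing.

Moreover, consider a sequence of such configurations with $\zeta-a_0\to\infty$, whose translated states converge locally to a translate $(u_*,\mu_*)$ of some $\bQ_{c'}$. Then
\begin{equation}\label{Mlim}
\mathcal M-G(t,\zeta)\to\int(1-\chi)(dn_*-\lambda\,d\mu_*).
\end{equation}
\end{lem}

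\begin{proof}
We choose, in this order, $A$ large, $\lambda$ small, $\eta_0$ small, $D$ large and $\delta$ small. Implicit constants depend on $c$ but not on these parameters. Fix $t$, translate so that $\zeta(t)=0$, and let $m(a)=\int\chi'(x-a)d\mu$.

Call $a$ admissible if it competes in the definition of $\mathcal M$. Within distance $1$ of the admissible set we have $|u|\lesssim\eta_0^{1/2}$, so $|n|\le\frac\lambda2\mu$ there. On the admissible set, therefore,
\[
\tfrac12\lambda m\le\partial_aG\le2\lambda m.
\]

\emph{Step 1: the maximizer.} On the left tail of the solitary wave, $W\sim e^a$, $\partial_aW\ge\frac34W$ and $m\lesssim W^2$. For $A$ large and $\delta$ small, it follows that $\partial_a\Psi<0$ on $[-3D,-D]$. So any maximizer $a$ satisfies $a\le-3D$.

We only compare $a$ with points on its right. From $\partial_a\Psi(a)\le0$, and from $\Psi(a')\le\Psi(a)$ for $a+1\le a'\le-D$, we get
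\begin{equation}\label{Max}
m(a)\le4AW(a)\,\partial_aW(a),\qquad\mu([a,a'-1])\le4A\big(W(a')^2-W(a)^2\big).
\end{equation}
The choice $a'=-D$ gives $W(a)\lesssim e^{-D}$ and $\mu([a,-D))\lesssim Ae^{-2D}$. Also $\int_{[-D,\infty)}e^{-x}d\mu\sim1$. Hence
\begin{equation}\label{Wsmall}
\sup_{[a,-D]}W+\int_a^{-D}W\,dx\lesssim e^{-D}.
\end{equation}

Split $W(a)=W_1+W_2+W_3$ according to $x<a$, $a\le x<-D$ and $x\ge-D$. Put $\rho=e^a$, so that $W_3\sim\rho$. By \eqref{Max}, \eqref{Wsmall} and $W(a+i)\le e^iW(a)$,
\[
W_2\lesssim A\sum_{0\le i\le-D-a}e^{-i}W(a+i)^2\lesssim Ae^{-D}W(a).
\]
By \eqref{Max} we also have $\int\sech(x-a)\tanh(x-a)\,d\mu=\partial_aW(a)\ge0$, and $\mu([a-\frac12,a))\lesssim AW(a)^2$. Hence $W_1\lesssim W_2+W_3+AW(a)^2$. We conclude that
\[
W(a)\sim\rho,\qquad W_2\lesssim Ae^{-D}\rho,\qquad m(a)\lesssim A\rho^2.
\]

\emph{Step 2: the time derivative at the maximizer.} On $(a,a+1)$ we have $R\gtrsim\rho$ and $L\gtrsim W_1$. By \eqref{Flux}, taking $\eta_0\le1/A$,
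\[
\int\chi'(x-a)\,dk\ge c_1\rho W_1,\qquad\Big|\int\chi'(x-a)\,dj\Big|\lesssim\eta_0^{1/2}m+\rho\,m^{1/2}\lesssim A^{1/2}\rho^2 .
\]
Next,
\[
\partial_tW(a)=-\int\sech(x-a)\tanh(x-a)\,dj.
\]
On $x\ge-D$ the kernel equals $2\rho e^{-x}(1+O(e^{-2D}))$. Since $j=c\mu$ for the solitary wave, this region contributes at most $-c_2\rho$.

On $x<-D$ we use $|j|\lesssim\mu+W^2dx$. To the part of $W$ generated by $\mu|_{x<-D}$ we apply \eqref{Young}. The remaining part of $W$ is $O(e^x)$. So this region contributes $O(W_1+W_2+e^{-D}\rho)$.

Collecting these bounds,
\[
\partial_t\Psi(t,a)\ge\rho W_1(c_1-CA\lambda)+\lambda\rho^2\big(c_3A-CA^{1/2}-CA^2e^{-D}\big)\ge0.
\]
The function $\Psi$ is $C^1$. By \eqref{Wsmall} and $a\le-3D$, a maximizer remains admissible at nearby times. Thus $\mathcal M$ is Lipschitz, and $\mathcal M'=\partial_t\Psi(t,a)\ge0$ a.e.

\emph{Step 3: proof of \eqref{Mlim}.} For the limit wave, $\Psi$ decreases on $(-\infty,-D]$, as in Step 1. So its supremum there is its limit at $-\infty$. Fix $D'>D$. Along the sequence, $\Psi-G(t,0)$ converges uniformly on $[-D',-D]$. For admissible $a\le-D'$ we have $\Psi(a)\le G(a)\le G(-D')$. Letting $D'\to\infty$ gives \eqref{Mlim}.
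\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S6}

\subsection{Separating curves}
We extract the waves one at a time, starting from the right. Call a $C^1$ curve $\ell(t)$ \emph{separating} if the following hold as $t\to+\infty$:
\begin{itemize}
\item $\ell'$ has a positive limit;
\item $\mu_t(\cdot+\ell(t))\to0$ vaguely;
\item $\mu_t((\ell,\infty))$ and $n_t((\ell,\infty))$ have limits $E_\ell$ and $F_\ell$.
\end{itemize}
For such a curve, $W\to0$ uniformly on $|x-\ell(t)|\le D_\ell(t)$, for some $D_\ell(t)\to\infty$. We set $\mu^\ell_t=(1-\chi(x-\ell(t)))\mu_t$.

By the sentence following \eqref{Kato}, $\mu_t((3Vt/4,\infty))\to0$ if $V$ is large. So $\ell_0=Vt$ is separating, with $E_{\ell_0}=0$.

\begin{prop}\label{Extract}
Let $\ell$ be separating, and let $\theta>0$ satisfy $\limsup_{t\to+\infty}\mu_t([4\theta t,\ell(t)])>0$. Then there are $c\ge3\theta$ and a $C^1$ curve $\zeta$, with $\zeta'\to c$ and $\ell-\zeta\to\infty$, such that $(u,\mu^\ell)(t,\cdot+\zeta(t))$ converges cleanly to $\bQ_c$.
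\end{prop}

\begin{proof}
Note that $\lim\ell'\ge4\theta$. Fix $\eta\le\eta(\theta)$, smaller than half the value of $W(0)$ for $\bQ_{2\theta}$. Let
\[
X(t)=\sup\{x\le\ell(t):W(t,x)\ge\eta\}\in[-\infty,\infty).
\]
Then $\ell-X\to\infty$. If a translate of $(u,\mu^\ell)(t)$ is close, in the clean metric, to some $\bQ_{c'}$ with $c'\ge2\theta$, then $X(t)$ is within $O(1)$ of the translation parameter.

\emph{Step 1: localization.} Let $Z\ge X$ be a real function on some interval $[T,\infty)$, with $Z-2\theta t$ nondecreasing. We claim that, for $r\ge0$,
\begin{equation}\label{Clean}
\limsup_{t\to+\infty}\mu_t\big([Z(t)+r,\ell(t)]\big)\lesssim e^{-3r/2}.
\end{equation}
Take $t_1$ large with $Z(t_1)+r\le\ell(t_1)$, and let $\Gamma(t)=Z(t_1)+r-\theta(t_1-t)$. For $t\le t_1$,
\[
\Gamma(t)\ge Z(t)+r+\theta(t_1-t).
\]
So there is a last time $t_0\le t_1$ at which $\Gamma=\ell$, and $t_0\to\infty$ as $t_1\to\infty$. For $t\in[t_0,t_1]$, we have $W\le\eta$ on
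\[
\big[\Gamma-r-\theta(t_1-t),\ \Gamma+D_\ell(t)+\theta(t-t_0)\big].
\]
By \eqref{Kato}, $\int\Phi(x-\Gamma)d\mu$ increases by at most $Ce^{-3r/2}+o(1)$ on $[t_0,t_1]$. It equals $E_\ell+o(1)$ at $t_0$. At $t_1$ it is at least $E_\ell+\frac12\mu_{t_1}([\Gamma,\ell])-o(1)$. This proves \eqref{Clean}.

\emph{Step 2: limit solutions.} The function $X-3\theta t$ is unbounded above as $t\to\infty$. Otherwise \eqref{Clean} with $Z=3\theta t+C$ would contradict the hypothesis. Fix $T$ with $X(T)$ finite, and from now on let
\[
Z(t)=\sup_{T\le t'\le t}\big(X(t')+2\theta(t-t')\big).
\]
Then $\ell-Z\to\infty$. Let $\mathcal L$ be the set of nonzero solutions given by Lemma \ref{Comp} along points $(t_n,Z(t_n))$ with $t_n\to\infty$.

For $t\le0$ we have $Z(t_n+t)\le Z(t_n)+2\theta t$. By \eqref{Clean}, every element of $\mathcal L$ therefore satisfies \eqref{Loc} with $2\theta$ in place of $\theta$. So Theorem \ref{T2} assigns to it speeds $2\theta\le c_-\le c_+$.

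The convergence of the translates of $(u,\mu^\ell)$ is clean, locally uniformly in time. For $t\le0$ this follows from \eqref{Clean}. For $t>0$ we use in addition
\[
\Big|\frac d{dt}\int\chi\Big(\frac{x-a}r\Big)d\mu_t\Big|\lesssim\frac1r.
\]

Choose $t_n\to\infty$ at which $X-3\theta t$ is within $1$ of its supremum over $[T,t_n]$. Then $X(t_n)\le Z(t_n)$, and $Z(t_n+t)\le X(t_n)+1+3\theta t$ for $t\le0$. The corresponding limit is nonzero and satisfies \eqref{Loc} with $3\theta$. Consequently
\[
c:=\sup_{\mathcal L}c_+\in[3\theta,\infty).
\]

\emph{Step 3: good times.} When $t$ is large and some translate of $(u,\mu^\ell)(t)$ is cleanly close to $\bQ_c$, define $\zeta(t)$ by
\begin{equation}\label{Center}
\int\chi(x-\zeta(t))\,d\mu^\ell_t=c^2\int\chi\,(Q^2+Q'^2)\,dx.
\end{equation}
Let $\mathfrak d(t)$ be the clean distance from $(u,\mu^\ell)(t,\cdot+\zeta(t))$ to $\bQ_c$. While $\mathfrak d$ is small, $\zeta$ is unique and $C^1$ by the implicit function theorem, and $\mathfrak d$ is continuous. Since $j=c\mu$ for $\bQ_c$, the difference $\zeta'-c$ tends to zero as $\mathfrak d\to0$ and $t\to\infty$.

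Take an element of $\mathcal L$ with $c_+$ close to $c$, obtained along times $t_n$. Let $s(t)$ be its curve from Theorem \ref{T2}. Since $s'\to c_+>2\theta$, for $t$ large and then $n$ large both $X(t_n+t)$ and $Z(t_n+t)$ equal $Z(t_n)+s(t)+O(1)$. The bound $O(1)$ does not depend on the chosen element. A diagonal argument now gives new times $t_n\to\infty$ such that
\[
\sup_{[t_n,t_n+n]}\mathfrak d\to0,\qquad Z(t_n)=\zeta(t_n)+O(1).
\]

\emph{Step 4: persistence.} Suppose that $\mathfrak d(t)$ is not defined for all large $t$, or does not tend to zero. Then, for every small $\delta>0$, there is a first time $t_n'>t_n$ with $\mathfrak d(t_n')=\delta$. Moreover $t_n'-t_n\to\infty$.

On $[t_n,t_n']$ we have $\zeta'>2\theta$ and $X=\zeta+O(1)$, hence $Z=\zeta+O(1)$. So, along a subsequence, the limit $\tilde u$ at $(t_n',Z(t_n'))$ belongs to $\mathcal L$. Its speeds satisfy $2\theta\le c_-\le c_+\le c$.

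By Theorem \ref{T2} as $t\to-\infty$ and a diagonal argument, there are $t_n''\in[t_n,t_n']$ at which a translate of $(u,\mu^\ell)$ converges cleanly to $\bQ_{c_-}$. The translation parameter differs from $\zeta(t_n'')$ by $O(1)$, because $\mathfrak d\le\delta$ leaves little mass far to the right of $\zeta$, and leaves a definite mass near $\zeta$.

For $\delta$ small we may apply Lemma \ref{Gap} on $[t_n,t_n'']$, with $a_0=\zeta(t_n)-n$. Let $f(z)=z^3F_1-\lambda z^2E_1$. By \eqref{Mlim} and clean convergence,
\[
\mathcal M(t_n)\to F_\ell-\lambda E_\ell+f(c),\qquad\mathcal M(t_n'')\to F_\ell-\lambda E_\ell+f(c_-).
\]
Thus $f(c_-)\ge f(c)$. For $\lambda$ small, $f$ is strictly increasing on $[2\theta,\infty)$. Hence $c_-=c_+=c$.

By Theorem \ref{T2}, $\tilde u$ is a solitary wave of speed $c$. By \eqref{Center} and clean convergence, $\mathfrak d(t_n')\to0$. This is a contradiction, so $\mathfrak d(t)\to0$.
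\end{proof}

\subsection{End of proof of Theorem \ref{T1}}
In the setting of Proposition \ref{Extract}, let $\ell^+=\zeta-D(t)$, where $D(t)\to\infty$ slowly and $D'(t)\to0$. Then $\ell^+$ is separating, and $\mu_t((\ell^+,\ell))\to c^2E_1$. Since $\mu\ge(u^2+u_x^2)dx$, weak convergence improves to
\begin{equation}\label{Strong}
\|u(t)-cQ(\cdot-\zeta(t))\|_{H^1(\ell^+,\ell)}\to0.
\end{equation}

Start from $\ell_0=Vt$. Given $\ell_N$, let $\theta_N$ be the supremum of the $\theta>0$ for which $\limsup\mu_t([4\theta t,\ell_N])>0$. If there is no such $\theta$, set $\theta_N=0$ and stop. Otherwise apply Proposition \ref{Extract} with some $\theta\in(\theta_N/2,\theta_N)$. This gives a wave of speed
\[
c_{N+1}\in[\theta_N,4\theta_N]
\]
along a curve $x_{N+1}$, and a separating curve $\ell_{N+1}=\ell_N^+$.

The waves move apart from each other, and $\sum c_j^2E_1\le E_0$. Hence either the process stops or $\theta_N\to0$. Given $\beta>0$, take $N$ with $4\theta_N<\beta$. Then $\mu_t([\beta t,\ell_N])\to0$, and $c_j<\beta$ for $j>N$. Summing \eqref{Strong} gives the first limit in \eqref{Res} on $x\ge\beta t$. The symmetry $u\mapsto-u(t,-x)$ gives the waves of negative speed, and the same limit on $x\le-\beta t$.

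By the Sobolev inequality, $r_\beta\to0$ uniformly on $|x|\ge\beta t$. On $|x|\le\beta t$, the sum of the waves with $|c_j|\ge\beta$ is $O(\beta)+o(1)$, and $u$ is controlled by Lemma \ref{Slow}. This proves the second estimate in \eqref{Res}. Returning to the original normalization, and shifting each $x_j$ by a constant, completes the proof. \qed

\end{document}
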